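\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title[Dimension-free solvability of the biharmonic problem]
{Superharmonic envelopes and dimension-free $L^p$ solvability of the
biharmonic Dirichlet problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet problem for $\Delta^2$ in $\R^d$. We show that it is
solvable with $L^p$ data for $2\le p<24/7$, in every bounded Lipschitz domain
and in every dimension. The Regularity problem is then solvable for
$24/17<p\le2$. The ranges known until now shrink to $p=2$ as $d\to\infty$, while
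the examples of Pipher and Verchota exclude $p>4$ when $d\ge5$. We also prove
that in an arbitrary bounded open set, in every dimension, the gradient of the
solution with zero boundary data satisfies an $L^4$ estimate whose constant does
not depend on the set. The exponent $4$ is sharp. Both results come from a
weighted positivity inequality for $\Delta^2$, in which the weight is the
solution of an obstacle problem determined by the function itself.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, statement of results, history}\label{s1}

We study boundary value problems for the equation $\Delta^2u=0$ in rough domains
of $\R^d$. Our interest is in large $d$, where the boundary estimates of
De Giorgi--Nash--Moser type that usually carry an $L^2$ theory over to $L^p$ are
not available. All functions are real valued.

Let $\Omega$ be a bounded Lipschitz domain with connected boundary. We write
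$N_*$ for the non-tangential maximal operator associated to a regular family of
cones, and $n.t.$ for non-tangential convergence almost everywhere. The space
$W\!A^{1,p}$ is the closure in $L^p(\partial\Omega)$ of the arrays
$(\psi,\nabla\psi)|_{\partial\Omega}$, $\psi\in C_0^\infty(\R^d)$. The Dirichlet
problem is
\begin{equation}\tag{D$p$}
\begin{cases}
\Delta^2u=0\ \text{ in }\Omega\\
(u,\nabla u)\to(f_0,f_1)\in W\!A^{1,p}\ \ n.t.\\
\|N_*(\nabla u)\|_{L^p(\partial\Omega)}\le C\|f_1\|_{L^p(\partial\Omega)}.
\end{cases}
\end{equation}
In the Regularity problem (R$p$) the data have one more tangential derivative in
$L^p$, and the required estimate is
$\|N_*(\nabla^2u)\|_p\le C\|\nabla_{\tan}f_1\|_p$. We call a problem solvable if
it has a unique solution for all data.

Our first result is the following.

\begin{theorem}\label{tLip}
Let $d\ge5$, and let $\Omega\subset\R^d$ be a bounded Lipschitz domain with
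connected boundary. Then {\rm(D$p$)} is solvable for $2\le p<24/7$.
\end{theorem}

Kilty and Shen \cite{KS} proved that, in any such domain and for $1<p<\infty$,
(D$p$) is solvable if and only if (R$p'$) is. We therefore obtain

\begin{corollary}
In the same domains, {\rm(R$p$)} is solvable for $24/17<p\le2$.
\end{corollary}

The second result requires nothing of the boundary. For an open set $\Omega$ we
let $H^2_0(\Omega)$ be the closure of $C_0^\infty(\Omega)$ in $H^2(\R^d)$, so
that its elements are extended by zero.

\begin{theorem}\label{tOpen}
Let $d\ge5$, let $\Omega\subset\R^d$ be any bounded open set, and let
$u\in H^2_0(\Omega)$ solve $\Delta^2u=f$ in $\Omega$. Then
\begin{equation}\label{eL4}
\|\nabla u\|_{L^4(\Omega)}\le C\|f\|_{L^{4d/(d+12)}(\Omega)},
\end{equation}
where $C$ depends only on $d$. If $p>4$, then $\|\nabla u\|_p$ has no bound
uniform over the smooth open subsets of the unit ball, even for $f\equiv1$.
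\end{theorem}

For comparison, the energy estimate gives only $\nabla u\in L^{2d/(d-2)}$. A
local version of \eqref{eL4} is proved in Lemma \ref{lLocal}.

Both theorems rest on one inequality. Let $q\ge3$ and let
$0\not\equiv u\in C^{1,1}(\R^d)$ have compact support. We define the
\emph{envelope} $U$ of $u$ by requiring that
\begin{equation}\label{eEnv}
U^{q-1}\ \text{ is the least superharmonic majorant of }\ |u|^{q-1}
\ \text{ in }\R^d .
\end{equation}
Thus $U>0$ and $U\ge|u|$; see Section \ref{s2}. We set
\[
\E_q(u)\equiv\int_{\R^d}U^{q-2}\big(|\nabla^2u|^2+|\nabla^2U|^2\big)
+U^{q-4}\big(|\nabla u|^4+|\nabla U|^4\big).
\]

\begin{theorem}\label{tKey}
Let $d\ge3$, and let $q=4$ or $q=9/2$. There is an absolute constant $C$ such
that, for all $u$ as above,
\begin{equation}\label{eKey}
\E_q(u)\le C\int_{\R^d}\Delta u\;\Delta\big(u\,U^{q-2}\big).
\end{equation}
\end{theorem}

The function $uU^{q-2}$ vanishes wherever $u$ does. It is therefore an
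admissible test function for the Dirichlet problem, whatever the shape of the
domain.

We next describe what was known. The starting point of this work is the paper of
Alfonseca, Auscher, Axelsson, Hofmann and Kim \cite{AAAHK} on second order
equations whose coefficients do not depend on the transverse variable $t$, a
class that includes constant coefficient equations above Lipschitz graphs. In
that theory, self-adjointness and invariance under translation in $t$ give the
Rellich estimates in $L^2$. The De Giorgi--Nash--Moser bounds are a standing
hypothesis, and the later passage to $L^p$ depends on them \cite{HMM}. The
biharmonic equation in a Lipschitz domain is the classical problem that has the
first of these ingredients and lacks the second.

Dahlberg, Kenig and Verchota \cite{DKV} solved (D$p$) for $p$ near $2$, and
Verchota \cite{V} did the same for (R$p$). Pipher and Verchota \cite{PV1,PV2}
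obtained all $p\ge2$ when $d=3$. They also showed that (D$p$) may fail for $p>6$
when $d=4$, and for $p>4$ when $d\ge5$. Shen \cite{S1,S2} proved that these
examples give the exact range for $4\le d\le7$. For $d\ge8$ the problem has
remained open (see \cite{Z}), and the best result known to us is that of Shen
\cite{S3}: (D$p$) is solvable for
\begin{equation}\label{eShen}
2-\varepsilon<p<2+\frac{4}{d-\lambda_d}+\varepsilon,\qquad
\lambda_d=\frac{d+10+2\sqrt{2(d^2-d+2)}}{7},
\end{equation}
with $\varepsilon>0$ depending on the domain. The number $2+4/(d-\lambda_d)$ is
about $3.22$ for $d=10$, $2.51$ for $d=20$ and $2.09$ for $d=100$. It tends to
$2$, and it is smaller than $24/7$ for every $d\ge9$. Larger ranges are known
under geometric restrictions, such as convexity \cite{S3} or quasiconvexity
\cite{Z}.

Theorem \ref{tLip} thus shows that the range of solvability does not collapse as
the dimension grows. It does not determine that range completely. For $d\ge9$
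the exponents $24/7\le p\le4$ remain undecided, and for $d=8$ the range
\eqref{eShen} is still the better one.

In arbitrary open sets, Maz'ya \cite{M} proved that solutions are bounded when
$d\le7$, and Mayboroda and Maz'ya \cite{MM} proved that their gradients are
bounded when $d=3$. A bounded function in $H^2$ has its gradient in $L^4$, so
the new case of Theorem \ref{tOpen} is $d\ge8$. The method of \cite{M} is to
test the equation against $u$ times the fundamental solution, and the resulting
form is positive only if $d\le7$. The range \eqref{eShen} is obtained in the
same way, with other powers of $|X|$ as weights. On the other hand, Moser's test
function $|u|^{q-2}u$ does not give a positive form on functions that change
sign; see Langer and Maz'ya \cite{LM}. Our test function follows the idea of
weighted positivity from \cite{M}. The difference is that the weight is adapted
to $u$, as Moser's is, while staying away from zero on the nodal set of $u$.

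Three other ideas are borrowed. Adding integrals of divergences so as to make an
integrand pointwise positive is a familiar device, made systematic by J\"ungel
and Matthes \cite{JM}. Our substitute for the Rellich identity, Lemma
\ref{lStrip}(i), is the translation argument of Savar\'e \cite{Sa}. The last
step is Shen's criterion \cite{S2}, stated below as Theorem \ref{tShen}.

We write $X=(x,t)\in\R^{d-1}\times\R$ and $B_r=\{|X|<r\}$. Matrices carry the
Hilbert--Schmidt norm, and integrals without a domain are over $\R^d$.
Constants are absolute in Sections \ref{s2} and \ref{s3}. Afterwards they may
depend on $d$, and in Section \ref{s5} also on $p$ and the Lipschitz character.

Section \ref{s2} contains the properties of the envelope, and Section \ref{s3}
the proof of Theorem \ref{tKey}. Section \ref{s4} treats arbitrary open sets,
and Section \ref{s5} Lipschitz domains. The sharpness assertion of Theorem
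\ref{tOpen} is checked in an appendix.

\section{Some consequences of superharmonicity}\label{s2}

Fix $q\ge3$ and $u$ as in \eqref{eEnv}. Then $\psi=|u|^{q-1}$ is a compactly
supported $C^{1,1}$ function. Its least superharmonic majorant $h=U^{q-1}$
minimizes the Dirichlet integral among the functions in $\dot H^1(\R^d)$ lying
above $\psi$. We use two classical facts about this obstacle problem (see
\cite{KSt}): $h$ is harmonic in the open set $\{h>\psi\}$, and it satisfies the
Lewy--Stampacchia inequality
\[
0\le-\Delta h\le(-\Delta\psi)_+ .
\]
Hence $h$ is the Newtonian potential of a non-zero, non-negative, bounded
function with compact support. In particular $h>0$, and $h\in W^{2,r}_{loc}$ for
every $r<\infty$. For large $|X|$ we have $h\approx|X|^{2-d}$ and
$|\nabla^jh|=O(|X|^{2-d-j})$.

In this section and the next we use the notation
\begin{gather*}
\alpha=q-2,\qquad \rho=U^q,\qquad v=\frac uU,\qquad
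\mu=\frac{-\Delta h}{(\alpha+1)h}\ge0,\\
g=\nabla\log U,\qquad H=\nabla^2\log U,\qquad V=|g|^2,\\
D=g\cdot\nabla v,\qquad \ell=\rho^{-1}\dv(\rho\nabla v)=\Delta v+qD .
\end{gather*}
Since $h=U^{\alpha+1}$, we have
\begin{equation}\label{eDiv}
\dv g=-(\alpha+1)V-\mu,\qquad \dv(\rho g)=\rho\,(V-\mu),\qquad \nabla V=2Hg .
\end{equation}
The function $v$ has compact support, belongs to $W^{2,r}\subset C^1$, and
satisfies $|v|\le1$. On the contact set $\{|v|=1\}$ it follows that
$\nabla v=0$, and hence that $\nabla^2v=0$ a.e. Off this set, $\mu=0$.
Therefore
\begin{equation}\label{eContact}
\mu\,v^2=\mu,\qquad \mu\,D=0,\qquad \mu\,\ell=0\qquad\text{a.e.}
\end{equation}

\begin{lemma}\label{lForm}
Let $Q\equiv\int\Delta u\,\Delta(uU^{q-2})$. Then
\[
Q=\int\rho\,\Big\{\ell^2-\alpha^2D^2-\alpha\,vV\ell-\alpha^2vVD
+\alpha(\alpha+1)V\mu+(\alpha+1)\mu^2\Big\}.
\]
\end{lemma}

\begin{proof}
We have $u=vU$ and $uU^{q-2}=vh$. By \eqref{eDiv},
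\begin{align*}
\Delta u&=U\big(\Delta v+2D+v(\dv g+V)\big)
=U\big(\ell-\alpha D-\alpha vV-v\mu\big),\\
\Delta(vh)&=h\big(\Delta v+2(\alpha+1)D-(\alpha+1)v\mu\big)
=h\big(\ell+\alpha D-(\alpha+1)v\mu\big).
\end{align*}
Multiply these, and use $Uh=\rho$ and \eqref{eContact}.
\end{proof}

\begin{lemma}\label{lNull}
Let $a$ and $b$ be smooth functions of one variable, evaluated at $v$. Then
\begin{align}
&\int\rho\,\Big\{a\,\big(2Hg\cdot g+V^2-V\mu\big)+a'\,VD\Big\}=0,\label{eI}\\
&\int\rho\,\Big\{b\,\big(|H|^2-\alpha\,Hg\cdot g+V\mu-\mu^2\big)
+b'\,Hg\cdot\nabla v\Big\}=0,\label{eII}\\
&\int\rho\,\Big\{vV\ell+V|\nabla v|^2+2v\,Hg\cdot\nabla v\Big\}=0.\label{eIII}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eDiv}, the integrands in \eqref{eI} and \eqref{eIII} are the
divergences of $\rho\,aVg$ and of $\rho\,vV\nabla v$. For \eqref{eII} we start
from the identity
\[
\dv\big(Hg-g\dv g\big)=|H|^2-(\dv g)^2 .
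\]
It is immediate for smooth $\log U$, and by mollification it holds in the sense
of distributions for $\log U\in W^{2,r}_{loc}$, $r>d$. We test it against
$\rho b$, whose gradient is $\rho(qb\,g+b'\nabla v)$. Note that
\[
-(\dv g)^2-qV\dv g=\big((\alpha+1)V+\mu\big)(V-\mu)
=(\alpha+1)V^2-\alpha V\mu-\mu^2,
\]
and that $-D\dv g=(\alpha+1)VD$ by \eqref{eContact}. The result is
\begin{multline*}
\int\rho\,\Big\{b\,\big(|H|^2+q\,Hg\cdot g+(\alpha+1)V^2-\alpha V\mu-\mu^2\big)\\
+b'\big(Hg\cdot\nabla v+(\alpha+1)VD\big)\Big\}=0 .
\end{multline*}
Subtracting $\alpha+1$ times \eqref{eI}, with $a=b$, gives \eqref{eII}.

There is no contribution from infinity. Indeed, for large $|X|$ we have $v=0$,
$\mu=0$, $\rho=O(|X|^{2-d})$, $g=O(|X|^{-1})$ and $H=O(|X|^{-2})$. So the
integrands are $O(|X|^{-d-2})$, and the vector fields are $O(|X|^{-d-1})$.
\end{proof}

The same bounds show that $\E_q(u)<\infty$.

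\section{Proof of Theorem \ref{tKey}: the weighted inequality}\label{s3}

We claim that it is enough to prove
\begin{equation}\label{eCoer}
\int\rho\,\big(\ell^2+|H|^2+V^2+V\mu\big)\le CQ .
\end{equation}
Let us assume this for now. From \eqref{eII} with $b\equiv1$, and from
\eqref{eIII} and Cauchy's inequality, we get
\[
\int\rho\,\mu^2+\int\rho\,V|\nabla v|^2\le CQ .
\]
The compactly supported function $W=vU^{q/2}$ satisfies
\[
\Delta W=U^{q/2}\Big(\ell+v\big(\tfrac q2\dv g+\tfrac{q^2}4V\big)\Big).
\]
By \eqref{eDiv}, therefore, $\|\nabla^2W\|_2^2=\|\Delta W\|_2^2\le CQ$. Since
\[
\big|\nabla^2W-U^{q/2}\nabla^2v\big|\le CU^{q/2}\big(V^{1/2}|\nabla v|+|H|+V\big),
\]
it follows that $\int\rho|\nabla^2v|^2\le CQ$. Next, an integration by parts
gives
\[
\int\rho|\nabla v|^4=-\int v\,\dv\big(\rho|\nabla v|^2\nabla v\big)
\le\int\rho\,|\nabla v|^2\big(|\ell|+2|\nabla^2v|\big),
\]
so that $\int\rho|\nabla v|^4\le CQ$. Finally, $\nabla U=Ug$,
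$\nabla^2U=U(H+g\otimes g)$ and $u=vU$. Hence
\[
\E_q(u)\le C\int\rho\,\big(|\nabla^2v|^2+|\nabla v|^4+|H|^2+V^2\big)\le CQ,
\]
which is \eqref{eKey}.

\begin{proof}[Proof of \eqref{eCoer}]
Let $A$ be a constant, to be chosen, and put
\[
a=A-\frac{\alpha^2}2(1-v^2),\qquad b=\alpha+1+\alpha^2(1-v^2),\qquad
\sigma=\frac{\alpha(\alpha-1)}2 .
\]
Then $a'=\alpha^2v$ and $b'=-2\alpha^2v$. By \eqref{eContact},
$a\mu=A\mu$ and $b\mu=(\alpha+1)\mu$. To the formula of Lemma \ref{lForm} we add
\eqref{eI}, \eqref{eII}, and $\alpha^2$ times \eqref{eIII}. The terms in $vVD$,
in $v\,Hg\cdot\nabla v$ and in $\mu^2$ cancel. The terms containing $\ell$ add up
to $\ell^2+2\sigma vV\ell$. After completing the square we are left with
\begin{equation}\label{eSOS}
Q=\int\rho\,\Big\{(\ell+\sigma vV)^2+\alpha^2\big(V|\nabla v|^2-D^2\big)
+\big((\alpha+1)^2-A\big)V\mu+\mathcal R\Big\},
\end{equation}
where
\[
\mathcal R=b\,|H|^2+(2a-\alpha b)\,Hg\cdot g+(a-\sigma^2v^2)\,V^2 .
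\]
The second term in \eqref{eSOS} is non-negative, by the Cauchy--Schwarz
inequality. We take $A=6$ if $q=4$, and $A=17/2$ if $q=9/2$. Then
$(\alpha+1)^2-A$ equals $3$ or $15/4$.

It remains to show that $\mathcal R\ge c(|H|^2+V^2)$. The three coefficients
$c_1,c_2,c_3$ of $\mathcal R$ are affine functions of $v^2\in[0,1]$, so we need
only consider $v^2=0$ and $v^2=1$. As $|Hg\cdot g|\le|H|V$, it suffices to check
there that $c_1>0$ and $c_2^2<4c_1c_3$. The values are as follows.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c||c|c|c||c|c}
q&v^2&c_1&c_2&c_3&c_2^2&4c_1c_3\\ \hline
4&1&3&6&5&36&60\\
4&0&7&-6&4&36&112\\
9/2&1&7/2&33/4&319/64&2178/32&2233/32\\
9/2&0&39/4&-109/8&43/8&11881/64&13416/64
\end{array}
\]
The inequality holds in each row. Since
$\ell^2\le2(\ell+\sigma vV)^2+2\sigma^2V^2$, we obtain \eqref{eCoer}.
\end{proof}

\section{Proof of Theorem \ref{tOpen}: arbitrary open sets}\label{s4}

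From now on $d\ge5$, $q\in\{4,9/2\}$ and $\alpha=q-2$. Because $|u|\le U$, the
second derivatives of $U^{q/2}$, of $uU^{\alpha/2}$ and of $|u|^{q/2}$ have
$L^2$ norm at most $C\E_q(u)^{1/2}$. (For the last function we use $q\ge4$.)
These functions tend to zero at infinity, so Sobolev's inequality gives
\begin{equation}\label{eSob}
\big\|U^{q/2}\big\|_{\frac{2d}{d-4}}
+\big\|U^{\alpha/2}(|\nabla u|+|\nabla U|)\big\|_{\frac{2d}{d-2}}
\le C\,\E_q(u)^{1/2}.
\end{equation}

\begin{proof}[Proof of \eqref{eL4}]
Suppose first that $\Omega$ and $f$ are smooth. Then $u$ is smooth up to the
boundary, and its extension by zero is $C^{1,1}$. We may assume
$u\not\equiv0$. Take $q=4$. Then $uU^2\in H^2_0(\Omega)$. The exponent dual to
$r=4d/(d+12)$ is $r'=4d/(3d-12)$. By Theorem \ref{tKey} and \eqref{eSob},
\[
\E_4(u)\le C\int f\,uU^2\le C\|f\|_r\|U\|^3_{4d/(d-4)}
\le C\|f\|_r\,\E_4(u)^{3/4}.
\]
Since $\|\nabla u\|_4^4\le\E_4(u)<\infty$, this proves \eqref{eL4}.

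For general $\Omega$, choose smooth open sets $\Omega_j$ increasing to $\Omega$.
The solution in $\Omega_j$ is the orthogonal projection of $u$ onto
$H^2_0(\Omega_j)$, for the inner product $\int\Delta u\,\Delta\Phi$. These
projections converge to $u$ in $H^2$, and Fatou's lemma applies. Finally, smooth
functions are dense in $L^r(\Omega)$, which embeds in $H^{-2}(\Omega)$ because
$r\ge2d/(d+4)$.
\end{proof}

We shall need a local form of this estimate. Let $\Omega$ be open. We call $w$ a
\emph{local solution} in $B_R$ if $w\in H^2(B_R)$, if
$\zeta w\in H^2_0(\Omega\cap B_R)$ for all $\zeta\in C_0^\infty(B_R)$, and if
$\Delta^2w=0$ in $\Omega\cap B_R$. For $\eta\in C_0^\infty(B_R)$, put
$Tw=2\nabla\eta\cdot\nabla w+w\Delta\eta$. If $\Phi\in H^2_0(\Omega)$, then
$\int\Delta w\,\Delta(\eta\Phi)=0$, and so
\[
\int\Delta(\eta w)\,\Delta\Phi=\int Tw\,\Delta\Phi-\int\Delta w\;T\Phi .
\]
Integrating by parts once, in the second term or in the first, we obtain the two
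bounds
\begin{align}
\Big|\int\Delta(\eta w)\,\Delta\Phi\Big|
&\le C\int\Big(\sum_{j=1}^3|\nabla^j\eta|\Big)\big(|w|+|\nabla w|\big)
\sum_{j=0}^2|\nabla^j\Phi|,\label{eComm1}\\
\Big|\int\Delta(\eta w)\,\Delta\Phi\Big|
&\le C_\eta\,\|w\|_{H^2(\supp\eta)}\,\|\Phi\|_{H^1}.\label{eComm2}
\end{align}
For $R=2$, the choice $\Phi=\eta w$ in \eqref{eComm1} gives Caccioppoli's
inequality
\begin{equation}\label{eCacc}
\|w\|_{H^2(B_{3/2})}\le C\|w\|_{H^1(B_2)}.
\end{equation}

\begin{lemma}\label{lLocal}
Let $\Omega$ be any open set, and let $w$ be a local solution in $B_2$. Then
\[
\|\nabla w\|_{L^4(B_1)}+\big\|\,|w|^{9/4}\big\|_{H^2(B_1)}^{4/9}
\le C\|w\|_{H^1(B_2)},
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
We first reduce to smooth sets. Let $\zeta\in C_0^\infty(B_2)$ equal $1$ on
$B_{3/2}$, and let smooth open sets $\Omega_j$ increase to $\Omega\cap B_2$. The
projections $w_j$ of $\zeta w$ onto $H^2_0(\Omega_j)$ converge to $\zeta w$ in
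$H^2$. Each $w_j$ is a local solution in $B_{3/2}$ for $\Omega_j$, and by
boundary regularity it is locally $C^{1,1}$ in $B_{3/2}$. By weak lower
semicontinuity it is enough to prove the estimate for $w_j$, with $B_{3/2}$ in
place of $B_2$. We drop the index $j$.

Take $\chi\in C_0^\infty(B_{3/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Let
$k=8d$, $\eta=\chi^k$ and $u=\eta w$. We may assume $u\not\equiv0$. Put
\[
\E=\E_q(u),\qquad \Phi=uU^\alpha,\qquad F=|w|+|\nabla w|,\qquad
Y=|u|+|\nabla u| .
\]
In the rest of the proof, integrals and norms are taken over $B_{3/2}$. By the
definition of $\E$ and by \eqref{eSob},
\[
\Big\|U^{-\alpha/2}\sum_{j=0}^2|\nabla^j\Phi|\Big\|_2\le C\E^{1/2}.
\]
Theorem \ref{tKey} and \eqref{eComm1} therefore give
\begin{equation}\label{eAbs}
\E\le C\,\E^{1/2}\Big(\int U^\alpha\,(\chi^{k-3}F)^2\Big)^{1/2}.
\end{equation}

Now $Y\le CF$ and $\chi^{k-1}|w|=|u|^{1-1/k}|w|^{1/k}$. Hence
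\[
\chi^kF\le Y+C\chi^{k-1}|w|\le CY^{1-1/k}F^{1/k}.
\]
Setting $\theta=4/k$, we deduce that
\[
\chi^{k-3}F=(\chi^kF)^{1-3/k}F^{3/k}\le CY^{1-\theta}F^\theta .
\]
Let $\beta=\alpha\theta/(1-\theta)$, so that $\beta d/2\le1$. By H\"older's
inequality and \eqref{eSob},
\begin{align*}
\int U^\alpha(\chi^{k-3}F)^2
&\le C\Big(\int U^\beta\,\big(U^{\alpha/2}Y\big)^2\Big)^{1-\theta}
\|F\|_2^{2\theta}\\
&\le C\Big(\|U^\beta\|_{d/2}\,\big\|U^{\alpha/2}Y\big\|^2_{\frac{2d}{d-2}}
\Big)^{1-\theta}\|F\|_2^{2\theta}\\
&\le C\,\E^{(1+\beta/q)(1-\theta)}\|F\|_2^{2\theta}
=C\,\E^{1-2\theta/q}\|F\|_2^{2\theta}.
\end{align*}
We insert this in \eqref{eAbs}. Since $\E$ is finite, we conclude that
$\E\le C\|F\|_2^q$. As $u=w$ in $B_1$, the case $q=4$ bounds the first term in
the lemma, and the case $q=9/2$ bounds the second.
\end{proof}

\section{Proof of Theorem \ref{tLip}: Lipschitz domains}\label{s5}

We write $I(Z,r)=\partial\Omega\cap B(Z,r)$ for surface balls. We use the
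solvability of (D$2$) and (R$2$) from \cite{DKV,V}, and the following theorem.

\begin{theorem}[Shen \cite{S2}]\label{tShen}
Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, $d\ge4$, and let $p>2$.
Suppose that there are $C_0$ and $r_0>0$ such that, for all
$Z\in\partial\Omega$ and $0<r<r_0$,
\begin{equation}\label{eRH}
\Big(\fint_{I(Z,r)}N_*(\nabla w)^p\Big)^{1/p}
\le C_0\Big(\fint_{I(Z,2r)}N_*(\nabla w)^2\Big)^{1/2}
\end{equation}
whenever $w$ solves {\rm(D$2$)} with data vanishing on $I(Z,3r)$. Then
{\rm(D$p$)} is solvable.
\end{theorem}

We shall deduce \eqref{eRH} from two estimates in a strip along the boundary.
In the next two lemmas $\Omega=\{(x,t):t>\varphi(x)\}$, where $\varphi$ is
Lipschitz and $\varphi(0)=0$. We set
\[
\Sigma_s=\{(x,t):\varphi(x)<t<\varphi(x)+s\}.
\]

\begin{lemma}\label{lStrip}
Let $w$ be a local solution in $B_2$ with $\|w\|_{H^1(B_2)}\le1$. Then, for
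$0<s<1/4$,
\[
{\rm(i)}\ \int_{\Sigma_s\cap B_{1/2}}|w|^2\le Cs^5,\qquad\qquad
{\rm(ii)}\ \int_{\Sigma_s\cap B_{1/2}}|w|^{9/2}\le Cs^4 .
\]
\end{lemma}

\begin{proof}
If $z\in H^2(B_1)$ vanishes below the graph, then two integrations along
vertical segments give
\begin{equation}\label{ePoin}
\int_{\Sigma_s\cap B_{1/2}}|z|^2\le Cs^4\int_{\Sigma_s\cap B_1}|\nabla^2z|^2 .
\end{equation}
Taking $z=|w|^{9/4}$ and using Lemma \ref{lLocal}, we obtain (ii).

For (i), let $u=\eta w$, where $\eta\in C_0^\infty(B_{3/2})$ equals $1$ on
$B_1$. The translate $u_s(x,t)=u(x,t-s)$ belongs to $H^2_0(\Omega)$, and
$\|\Delta u_s\|_2=\|\Delta u\|_2$. Therefore, by \eqref{eComm2} and
\eqref{eCacc},
\[
\|\nabla^2(u_s-u)\|_2^2=\|\Delta(u_s-u)\|_2^2
=-2\int\Delta u\,\Delta(u_s-u)\le C\|u_s-u\|_{H^1}\le Cs .
\]
But $u_s=0$ in $\Sigma_s$. Hence
$\int_{\Sigma_s\cap B_1}|\nabla^2w|^2\le Cs$, and (i) follows from
\eqref{ePoin}.
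\end{proof}

Let $N_*^c$ be the maximal operator formed with the part of each cone that lies
within distance $c$ of its vertex.

\begin{lemma}\label{lNT}
Let $2<p<24/7$. There is $c>0$, depending on $\|\nabla\varphi\|_\infty$ and on
the aperture of the cones, such that every local solution $w$ in $B_2$
satisfies
\[
\|N_*^c(\nabla w)\|_{L^p(I(0,c))}\le C\|\nabla w\|_{L^2(B_2)}.
\]
\end{lemma}

\begin{proof}
Since $w$ vanishes on a fixed proportion of $B_2$, we have
$\|w\|_{H^1(B_2)}\le C\|\nabla w\|_{L^2(B_2)}$. We may thus normalize so that
$\|w\|_{H^1(B_2)}\le1$. Write $p=2(1-\tau)+\frac92\tau$, that is,
$\tau=\frac25(p-2)$. By H\"older's inequality and Lemma \ref{lStrip},
\begin{equation}\label{eInterp}
\int_{\Sigma_s\cap B_{1/2}}|w|^p\le Cs^{5(1-\tau)+4\tau}=Cs^{5-\tau}.
\end{equation}

Let $X$ lie in the truncated cone with vertex $(x,\varphi(x))\in I(0,c)$, and
put $\delta=\dist(X,\partial\Omega)$. If $c$ is small, the ball $B(X,\delta/2)$
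is contained in $\Sigma_s\cap B_{1/2}\cap\{(y,t):|y-x|<s\}$ for some dyadic
number $s<1/4$ with $s\approx\delta$. The interior estimate for biharmonic
functions in this ball gives
\[
N_*^c(\nabla w)(x,\varphi(x))^p\le C\sum_{s}s^{-p-d}
\int_{\Sigma_s\cap B_{1/2}\cap\{|y-x|<s\}}|w|^p\,dy\,dt,
\]
the sum being over dyadic $s<1/4$. We integrate in $x\in\R^{d-1}$ and use
\eqref{eInterp}, to find that
\[
\int_{I(0,c)}N_*^c(\nabla w)^p\le C\sum_ss^{-p-1}s^{5-\tau}
=C\sum_ss^{(24-7p)/5}.
\]
The series converges, because $p<24/7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tLip}]
The case $p=2$ is in \cite{DKV}. Let $2<p<24/7$, and let $w$, $Z$ and $r$ be as
in Theorem \ref{tShen}, with $r_0$ small.

We may assume that $w$, extended by zero, is a local solution in $B(Z,2r)$. To
see this, approximate its data in $W\!A^{1,2}$ by the arrays of smooth functions
$\psi_j$. Let $\zeta\in C_0^\infty(B(Z,3r))$ equal $1$ on $B(Z,5r/2)$. Since the
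data vanish on $I(Z,3r)$, the arrays of $(1-\zeta)\psi_j$ have the same limit.
The corresponding solutions $w_j$ satisfy $N_*(\nabla w_j-\nabla w)\to0$ in
$L^2$. They also satisfy $N_*(\nabla^2w_j)\in L^2$, by the solvability of
(R$2$). So $w_j\in H^2(\Omega)$, and $w_j$ and $\nabla w_j$ have zero trace on
$I(Z,5r/2)$. Thus $w_j$ is a local solution, and \eqref{eRH} for $w_j$ implies
\eqref{eRH} for $w$ by Fatou's lemma.

Let $\kappa>0$ be a small constant. We cover $I(Z,r)$ by a bounded number of
surface balls $I(Z',c\kappa r)$ with $Z'\in I(Z,r)$, and apply Lemma \ref{lNT},
rescaled, in each ball $B(Z',2\kappa r)$. This gives
\begin{align*}
\Big(\fint_{I(Z,r)}N_*^{c\kappa r}(\nabla w)^p\Big)^{1/p}
&\le C\max_{Z'}\Big(r^{-d}\int_{\Omega\cap B(Z',2\kappa r)}|\nabla w|^2\Big)^{1/2}\\
&\le C\Big(\fint_{I(Z,2r)}N_*(\nabla w)^2\Big)^{1/2}.
\end{align*}
It remains to consider a point $X$ that lies in a cone with vertex in $I(Z,r)$,
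at distance at least $c\kappa r$ from the vertex. Such a point lies in the cones
over a fixed proportion of $I(Z,2r)$. Hence
$|\nabla w(X)|\le C\fint_{I(Z,2r)}N_*(\nabla w)$. This proves \eqref{eRH}, and
Theorem \ref{tShen} completes the proof.
\end{proof}

\section{Appendix: sharpness of the exponent in Theorem \ref{tOpen}}

Let $\Pi=\{X_1=X_2=X_3=X_4=0\}$. A logarithmic cut-off in the first four
variables shows that $H^2_0(B_1\setminus\Pi)=H^2_0(B_1)$. Let smooth open sets
$\Omega_j$, with closures contained in $B_1\setminus\Pi$, increase to
$B_1\setminus\Pi$. Let $u_j\in H^2_0(\Omega_j)$ solve $\Delta^2u_j=1$. Then
$u_j$ converges in $H^2$ to the solution in the ball, namely
\[
u=\frac{(1-|X|^2)^2}{8d(d+2)} .
\]
Suppose that $\|\nabla u_j\|_p$ were bounded for some $p\in(4,\infty)$. Then
$u_j\to u$ weakly in $W^{1,p}$. Since $p$ exceeds the codimension of $\Pi$, the
trace on $\Pi$ is a bounded operator on $W^{1,p}$. Each $u_j$ vanishes near
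$\Pi$, so $u$ would vanish on $\Pi\cap B_1$, which it does not. The case
$p=\infty$ follows, and the proof of Theorem \ref{tOpen} is complete.

\end{document}
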